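# Only finitely many irreducible Shimura varieties are not of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over all bounded symmetric domains and all irreducible congruence lattices, only finitely many quotients fail to be of general type. Torsion and cusps are allowed. In each dimension, all but finitely many quotients also satisfy the strong Green–Griffiths–Lang conjecture.

## 1. Introduction

Let $D$ be a bounded symmetric domain of dimension $n$, and let $G$ be the identity component of its group $\operatorname{Aut}(D)$ of biholomorphisms. We call a lattice $\Gamma\subset\operatorname{Aut}(D)$ irreducible, arithmetic or congruence if $\Gamma^0=\Gamma\cap G$ is. For arithmetic $\Gamma$ the quotient $X=\Gamma\backslash D$ is quasi-projective. It is *of general type* if its smooth projective models are.

Hulek and Sankaran [HS] record a pattern for the Siegel threefolds $\mathcal A_{1,p}$: they are rational for $p=5,7$ and of general type for large $p$. The underlying question is whether modular varieties are of general type with only finitely many exceptions. The best previous results treat particular families.

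- Finiteness is known for congruence curves; see [LMR].
- $\mathcal A_g$ is of general type for $g\ge7$ (Tai, Freitag, Mumford). For $g\ge16$ this holds for every polarisation type [Ta2].
- Borisov [Bor] proved finiteness for subgroups of $\mathrm{Sp}(4,\mathbb Z)$.
- Hilbert modular varieties of dimension greater than $6$ are of general type [Ts].
- Ma [Ma] proved finiteness for the orthogonal groups of lattices of signature $(2,n)$ with $n\ge21$ or $n=17$, and for stable orthogonal groups with $n\ge9$.
- Horinaga, Maeda and Yamauchi [HMY, HM1, HM2] treat several unitary and tube-type families over $\mathbb Q$.
- Green–Griffiths–Lang statements are known at high level [Na, Br] and for all but finitely many Hilbert modular varieties [RT, CRT].

We answer the question in general.

**Main Theorem.** *Up to isomorphism there are only finitely many pairs $(D,\Gamma)$, with $\Gamma\subset\operatorname{Aut}(D)$ an irreducible congruence lattice, such that $\Gamma\backslash D$ is not of general type.*

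Neither hypothesis can simply be dropped: consider products with the $j$-line, and non-congruence modular curves of genus zero. There are finitely many domains in each dimension, so the Main Theorem follows from the next two results.

**Theorem A.** *There is an absolute constant $n_0$ such that $\Gamma\backslash D$ is of general type whenever $\dim D\ge n_0$ and $\Gamma$ is an irreducible arithmetic lattice.*

Let $\omega$ be the Bergman form and put $v(\Gamma)=\int_X(\omega/2\pi)^n$.

**Theorem B.** *Fix $D$ and $0<\varepsilon<1$. For all but finitely many conjugacy classes of irreducible congruence lattices $\Gamma\subset\operatorname{Aut}(D)$, every smooth projective model $Y$ of $\Gamma\backslash D$ satisfies the following.*

1. *$(1-\varepsilon)v(\Gamma)\le\operatorname{vol}(K_Y)\le v(\Gamma)$.*
2. *A proper Zariski closed subset of $Y$ contains all entire curves and all positive-dimensional subvarieties not of general type.*

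*If no factor of $D$ is a ball, the word "congruence" can be omitted.*

**Corollary.** *Only finitely many types $(1,d_2,\dots,d_g)$, with $g$ arbitrary, give a moduli space of polarised abelian varieties that is not of general type. Up to scaling, only finitely many lattices $\Lambda$ of signature $(2,n)$, $n\ge3$, give a variety $\mathrm O^+(\Lambda)\backslash D$ that is not of general type.*

Indeed, these groups act absolutely irreducibly. Each therefore determines its rational space and form up to scaling, and preserves only finitely many lattices up to scaling.

The proofs give neither an explicit $n_0$ nor the list of exceptions.

Theorem B combines Benjamini–Schramm convergence [ABB, FHR] with Wronskians of Poincaré series. Its last step is the pseudometric argument of [Na, Br, CRT]. Theorem A starts from the Reid–Tai age [Ta1]. Most obstructions turn out to commute locally, and we remove them with Kiselman's minimum principle. (For ball quotients, compare the use of cusp geometry in [BT].) The remaining ones are removed by counting jets, as in [Ta1, GHS, Ma], with the polynomial method of Frankl and Wilson in place of volume formulas.

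## 2. Preliminaries

Let $\mathcal K(x,y)$ be the Bergman kernel of $D$ in its Harish-Chandra realisation, so that $\omega=i\partial\bar\partial\log\mathcal K(x,x)$. The form $\omega$ is the curvature of the invariant metric $|\cdot|$ on the canonical bundle $K_D$. A *form of weight $k$* is a $\Gamma$-invariant holomorphic section of $K_D^k$. A quasi-plurisubharmonic function $\varphi$ is *$c\omega$-psh* if $i\partial\bar\partial\varphi\ge-c\omega$.

We use the following standard facts [BB, Mu].

- The Baily–Borel compactification $X^*$ carries an ample $\mathbb Q$-line bundle $L$ extending $K_D$, and $L^n=v(\Gamma)$. We also write $L$ for its pullback to a smooth projective model $Y\to X^*$.
- If $s_0$ locally generates a multiple of $L$, then $-\log|s_0|^2$ extends plurisubharmonically to $Y$. It is $O(\log|\log|q||)$ at a general point of any divisor $\{q=0\}$. In particular $|s_0|$ is locally bounded below, so a power of any bounded form extends to a section on $X^*$.
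- For neat $\Gamma$, the bounded forms of weight $k$ have dimension $(1+o(1))k^nv(\Gamma)/n!$.

Put $\kappa(x,y)=|\mathcal K(x,y)|^2/(\mathcal K(x,x)\mathcal K(y,y))$. Its integral over $y\in D$ is a finite constant. The sub-mean value inequality on small balls around the orbit of $y$ gives
$$\sup_x\sum_{\gamma\in\Gamma}\kappa(x,\gamma y)<\infty. \tag{1}$$

**Lemma 1.** *Let $A$ be a big and nef $\mathbb Q$-divisor on $Y$ and $F$ an effective one. Suppose that $\operatorname{vol}(A-F)\ge(1-\delta)A^n$. If $t\ge1$ and $t^n\delta<1$, then $A-tF$ is big.*

*Proof.* Put $\alpha=A-tF$ and $f(t)=A^n-\operatorname{vol}(\alpha)$. While $\alpha$ is big, [BFJ] gives $f'(t)=n\langle\alpha^{n-1}\rangle\cdot F$, where the positive product satisfies $\langle\alpha^{n-1}\rangle\cdot\alpha=\operatorname{vol}(\alpha)$ and $\langle\alpha^{n-1}\rangle\cdot A\le A^n$. Hence $tf'\le nf$, so $f(t)\le t^n\delta A^n$. Continuity of the volume finishes the proof. ∎

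## 3. Proof of Theorem B

Take a sequence of pairwise non-conjugate lattices as in the theorem. We show that its late members satisfy (1) and (2). Both statements are birationally invariant, so we may choose $Y$.

**Step 1: most points are thick.** Call $x$ *$R$-thick* if $d(x,\gamma x)\ge R$ for all $\gamma\ne1$. For each $R$, the proportion of $R$-thick points in $X$ tends to $1$. For lattices in $G$ this is [FHR, Theorem A] in the congruence case, and [ABB, Theorem 1.5] when no factor is a ball.

For lattices in $\operatorname{Aut}(D)$, these theorems apply to the groups $\Gamma^0$, since a lattice has finite index in its normaliser. Thus any limit of the random conjugates $g^{-1}\Gamma g$ is a $G$-invariant random subgroup meeting $G$ trivially. Counting its elements gives a finite measure on $\operatorname{Aut}(D)$ invariant under conjugation by $G$. Orbits under conjugation by unipotent one-parameter groups are polynomial, so by Poincaré recurrence almost every element centralises $G$. Such an element is trivial, which proves the assertion for $\Gamma$.

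**Step 2: Wronskians.** By (1) the series
$$\mathcal B(x,y)=\sum_\gamma\mathcal K(\gamma x,y)^2\operatorname{Jac}_\gamma(x)^2$$
is a bounded form in $x$. By unfolding and the mean value property, it is a positive multiple of the reproducing kernel of the bounded forms of weight $2$. So $\mathcal B=\sum s_i(x)\overline{s_i(y)}$ for a basis $s_i$ of these forms.

For each set $I$ of $n+1$ indices, put
$$W_I=\det(s_i,\partial_1s_i,\dots,\partial_ns_i)_{i\in I}.$$
This is a form of weight $w=2n+3$. It is bounded, because Cauchy's estimates bound $|\nabla s_i|$.

Let $x$ be $R$-thick, and let $y,y'$ lie in the unit ball about $x$. The sub-mean value inequality bounds $\sum_{\gamma\neq1}\kappa(\gamma y,y')$ by a constant times the integral of $\kappa(\cdot,y')$ outside the ball of radius $R-3$ about $x$. After moving $x$ to the origin, $\mathcal B$ therefore tends to $\mathcal K^2$ near $(x,x)$ as $R\to\infty$, with all derivatives and uniformly in $\Gamma$.

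By the Cauchy–Binet formula, $\sum W_I\overline{W_I}$ is the determinant of the matrix of $1$-jets of $\mathcal B$ on the diagonal. For $\mathcal K^2$ that determinant is a positive constant times $\mathcal K^w$. Hence on the $R$-thick part
$$i\partial\bar\partial\log\sum W_I\overline{W_I}\ge(1-o_R(1))\,w\omega. \tag{2}$$

Choose $Y$ so that $[s_i]$ and $[W_I]$ are morphisms to projective spaces. Write $wL=P+F$, where $P$ is the pullback of the hyperplane class under $[W_I]$ and $F\ge0$ is the fixed part. By (2) and Step 1, $P^n\ge(1-o(1))(wL)^n$.

Let $U\subset Y$ be a dense Zariski open set that maps isomorphically into the part of $X$ where $\Gamma$ acts freely. Let $\omega_Y$ be a Kähler form on $Y$. In the rest of this section $C$ may depend on $\Gamma$. We claim that on $U$
$$\Big(\sum|W_I|^2\Big)\omega\le C\omega_Y. \tag{3}$$
Complete an $\omega$-unit vector $e$ to an orthonormal frame and expand $W_I$ along its first two columns. This gives
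$$|W_I|^2\le C\sum|s_i\nabla_es_j-s_j\nabla_es_i|^2.$$
Up to a constant, the right side is $(\sum|s_i|^2)^2$ times the squared Fubini–Study length of $e$ under the morphism $[s_i]$. This proves (3).

**Step 3: lowering the weight.** Fix a small $\eta>0$ and an integer $t\ge w/\eta$. By Lemma 1, $wL-tF$ is big for late members of the sequence. So some multiple $lwL$ has a nonzero section $s$ with $\operatorname{div}s\ge ltF$.

The function $\varphi=(lt)^{-1}\log|s|^2$ is $\eta\omega$-psh. Local generators of multiples of $L$ have norm bounded below, so $e^\varphi\le C\sum|W_I|^2$. Thus $e^\varphi$ is bounded, and by (3)
$$h:=e^\varphi\omega\le C\omega_Y.$$

**Step 4: conclusion.** Put $Z=(Y\setminus U)\cup\operatorname{div}s$. The metric $\omega$ has nonpositive bisectional curvature and negative holomorphic sectional curvature. So there is $c=c(D)>0$ with $-\operatorname{Ric}(\omega|_V)\ge c\,\omega|_V$ for every complex submanifold $V$. Take $n\eta<c$.

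Let $V\not\subset Z$ be a subvariety of dimension $a>0$. The volume form $h^a$ is bounded above on a resolution $V'$ of $V$. It therefore defines a singular metric on $K_{V'}$ with positive curvature current, which is at least $(c-a\eta)\omega$ on a Zariski open set. By [Bou], the volume of a line bundle is at least the integral of the top power of the absolutely continuous part of any positive current in its class. So $K_{V'}$ is big.

For $V=Y$ we may take $c=1$, and we get $\operatorname{vol}(K_Y)\ge(1-n\eta)^nv(\Gamma)$. The upper bound holds because pluricanonical forms give sections of multiples of $L$.

Finally, let $f:\mathbb C\to Y$ be nonconstant with image not in $Z$. Write $f^*h=\lambda\,i\,dz\wedge d\bar z$. Then $\lambda$ is locally bounded, and $\Delta\log\lambda\ge c'\lambda$ off a discrete set for some $c'>0$. The inequality extends across that set in the sense of distributions. The Ahlfors–Schwarz lemma gives $\lambda=0$, a contradiction. ∎

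## 4. Theorem A: reduction to local monodromy

Suppose that Theorem A fails along a sequence with $n\to\infty$. From now on, the word "bounded" and the constants $C,c>0$ are uniform along this sequence, and assertions concern its late members.

Write $D=D_1\times\dots\times D_r$ with irreducible factors, and $\mathfrak g=\operatorname{Lie}G$. The lattice $\Gamma^0$ comes from an absolutely simple adjoint group over a totally real field $F$ of degree $d$. This group is noncompact at $r$ real places and compact at the others. Let $p$ be its dual Coxeter number and put $\rho=d/r$.

Pass to a subsequence in which each of $r,d,p,\operatorname{rank}D$ is bounded or tends to infinity. At least one of $r,p$ tends to infinity.

Let $\mathfrak g_F\subset\mathfrak g$ be the Lie algebra over $F$. By Borel density, $\operatorname{Ad}\Gamma^0$ spans $\operatorname{End}_F(\mathfrak g_F)$ over $\mathbb Q$. So every $\gamma\in\Gamma$ preserves $\mathfrak g_F$ and is semilinear over an automorphism of $F$. Either $\gamma$ is $F$-linear, or it preserves no factor $D_j$.

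Choose $Y\to X^*$ to be an isomorphism over the part $X^\circ$ where $\Gamma$ acts freely, with $Y\setminus X^\circ$ a normal crossing divisor. Then
$$K_Y=L-\sum c_EE,$$
where $E$ runs over the components of that divisor.

Near a general point of $E$ take coordinates $(q,w)$ with $E=\{q=0\}$, and put $q=e^{2\pi i\tau}$. The map to $X$ lifts to a map $\Phi(\tau,w)\in D$ with $\Phi(\tau+1,w)=\gamma\Phi(\tau,w)$. We use the monodromy, nilpotent orbit and $\mathrm{SL}_2$-orbit theorems in the following form [Sch]; see [AMRT, Chapter III] for the Hermitian setting.

- **(S1)** We have $\gamma=\gamma_se^u$ with commuting factors, where $\gamma_s$ has finite order $\nu$ and $u\in\mathfrak g$ satisfies $(\operatorname{ad}u)^3=0$.
- **(S2)** The map $\Psi=e^{-\tau u}\Phi$ to the compact dual $\check D$ is holomorphic in $(q^{1/\nu},w)$, including at $q=0$. Its value $z_\infty$ there satisfies $e^{\tau u}z_\infty\in D$ for large $\operatorname{Im}\tau$.
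- **(S3)** If $u\neq0$, some homomorphism $\mathfrak{sl}_2(\mathbb R)\to\mathfrak g$ induces a holomorphic totally geodesic embedding of the upper half-plane and sends $\partial_\tau$ to $u$.

Let $e^{2\pi i\theta_j}$, with $0\le\theta_j<1$, be the eigenvalues of $\gamma_s$ on $T_{z_\infty}\check D$. The *age* of $\gamma$ is $\sum\theta_j$.

The total space of $K_{\check D}$ maps equivariantly to $H^0(\check D,K^{-1})^*$, and the squared norm on $K_D$ is the restriction of a $G$-invariant Hermitian form on this vector space. In particular, $|e^{\tau u}\psi|^2$ is a polynomial in $\operatorname{Im}\tau$ whose coefficients are smooth in $\psi\in K_{\check D}$.

**Lemma 2.** *We have $c_E\le1-\sum\theta_j$. If $\gamma=1$, then $c_E\le0$.*

*Proof.* By Section 2, the density of $\omega^n$ in the coordinates $(q,w)$ is $|q|^{-2c_E+o(1)}$. If $\gamma=1$, then $\Phi$ extends holomorphically and this density is bounded.

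In general, take coordinates $z_j$ at $z_\infty$ that diagonalise $\gamma_s$, and put $\psi=dz_1\wedge\dots\wedge dz_n$. Transporting $d\Phi$ by $e^{-\tau u}$ gives $d\Psi+u(\Psi)d\tau$. By equivariance its $j$-th component, in the basis $d\tau,dw$, is $O(|q|^{\theta_j})$.

The polynomial $|e^{\tau u}\psi(z_\infty)|^2$ is eventually positive, and $\Psi-z_\infty$ is exponentially small. So $|e^{\tau u}\psi(\Psi)|^2$ is bounded below. The density is therefore $O(|q|^{2\sum\theta_j-2})$. ∎

Call $E$ *bad* if $c_E>0$. Call the $\Gamma$-conjugates of the monodromies of bad divisors *bad elements*. They are nontrivial and have age less than $1$.

Say that $\varphi$ *clears* $E$ if it is $\Gamma$-invariant, $\omega$-psh and bounded above, and if for each fixed $w$
$$\varphi(\Phi(\tau,w))\le4\log|q|^2+O(\log\operatorname{Im}\tau).$$
The implied constant may depend on all the data.

**Proposition 3.** *Some function $\varphi_1$ clears all bad divisors with $u\ne0$, and some $\varphi_2$ clears all bad divisors with $u=0$.*

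*Proof of Theorem A, assuming Proposition 3.* The function $(\varphi_1+\varphi_2)/4$ is $\frac12\omega$-psh and bounded above. It defines a positive current on $Y$ in the class $L/2$, with generic Lelong number at least $1$ along each bad divisor. By Siu's decomposition, $L/2-\sum_{\rm bad}E$ is pseudoeffective. By Lemma 2,
$$K_Y\ge L/2+\Big(L/2-\sum_{\rm bad}E\Big),$$
so $K_Y$ is big. This contradicts the choice of the sequence. ∎

The rest of the paper proves Proposition 3. If there are no bad divisors of one kind, the corresponding function is $0$.

**Lemma 4.** *Bad elements are $F$-linear. The largest order $m$ of an eigenvalue of $\operatorname{Ad}\gamma$, for $\gamma$ bad, satisfies $m\le C\rho^5$.*

*Proof.* A cycle of $l\ge2$ factors, each of dimension $a$, contributes at least $a(l-1)/2$ to the age. So an element that preserves no factor has age at least $n/4$, and is not bad.

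Put $\Theta=\{0,\theta_1,\dots,\theta_n\}$. The graded pieces of $\mathfrak g_{\mathbb C}$ at $z_\infty$ are the tangent space $T$, its dual, and a subspace of $\operatorname{End}T$. So each eigenvalue of $\operatorname{Ad}\gamma$ on $\mathfrak g$ is $e^{2\pi i(\theta-\theta')}$ with $\theta,\theta'\in\Theta$.

We count the $m$-th roots of unity that can occur. Pairs with $\theta,\theta'\le m^{-1/4}$ give $O(m^{3/4})$ of them. At most $m^{1/4}$ elements of $\Theta$ exceed $m^{-1/4}$. Each coset of $\frac1m\mathbb Z$ contains $O(\sqrt m)$ elements of $\Theta$, because their sum is less than $1$. So the total is $O(m^{3/4})$.

If one primitive $m$-th root occurs, then by Galois conjugation a proportion at least $r/d$ of them occur at the noncompact places. Thus $\phi(m)\le C\rho\,m^{3/4}$, where $\phi$ is Euler's function. Since $\phi(m)\ge cm^{19/20}$, the lemma follows. ∎

## 5. Positive Killing fields and the cusps

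Give $D$ the metric defined by the Killing form $B$; its Kähler form is $2\omega$. At $x\in D$ write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $|\xi|_x$ and $\|\operatorname{ad}\xi\|_x$ be the Hilbert–Schmidt and operator norms of $\operatorname{ad}\xi$. Long roots have squared length $1/p$, so $\|\operatorname{ad}\xi\|_x\le|\xi|_x/\sqrt p$ for $\xi$ in $\mathfrak k$ or in $\mathfrak p$.

Let $X_\xi$ be the Killing field of $\xi\in\mathfrak g$, and write $\nabla X_\xi=JA_\xi$ with $A_\xi$ Hermitian. Put $\mu_\xi=\operatorname{tr}_{\mathbb R}A_\xi$. The Ricci tensor is $-\frac12$ times the metric, so the usual identities for Killing fields give, for $0\ne\psi\in K_{D,x}$,
$$\nabla\mu_\xi=-JX_\xi,\qquad\operatorname{Hess}\mu_\xi=A_\xi,\qquad\frac d{dt}\log|e^{it\xi}\psi|^2=\mu_\xi(e^{it\xi}x).$$

Call $\xi$ *positive* if $A_\xi\ge0$ everywhere. If $X_\xi$ has a zero, call the eigenvalues of $A_\xi$ there the *weights* of $\xi$. They do not depend on the zero chosen.

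**Lemma 5.**

1. *If $X_\xi$ has a zero and the weights are nonnegative, then $\xi$ is positive. If moreover the nonzero weights are at least $a$, then each $x$ equals $e^vo$, where $o$ is a zero, $v\in\mathfrak p_o$, and $\cosh\|\operatorname{ad}v\|\le1+\mu_\xi(x)/a$.*
2. *If $\xi$ is positive, then $|\nabla\mu_\xi|\le\mu_\xi/\sqrt2$, and $e^{it\xi}D\subset D$ for $t\ge0$.*
3. *If $\xi,\xi'$ are positive and commute, then $\mu_\xi(e^{it\xi'}x)$ is nonincreasing in $t$.*

*Proof.* (1) We may assume that $D$ is irreducible. Every geodesic lies in a maximal polydisc, whose factors have curvature $-1/p$. On it, $\mu_\xi$ is a sum of Killing potentials of the factors. Up to constants these are linear functions in the hyperboloid model, and such a function is convex if it is bounded below.

Let $o$ be the zero nearest to $x=e^vo$. Write $v=\sum t_je_j$, with $e_j$ unit vectors tangent to the factors of a polydisc and $t_1\ge t_2\ge\dots\ge0$. Then
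$$\mu_\xi(x)-\mu_\xi(o)=p\sum\langle A_\xi e_j,e_j\rangle\big(\cosh(t_j/\sqrt p)-1\big).$$
So $\mu_\xi\ge0$ on $D$, and $\mu_\xi$ is therefore convex. Since $v\perp\ker A_\xi$, we have $\langle A_\xi e_1,e_1\rangle\ge at_1^2/|v|^2\ge a/p$. Finally $\|\operatorname{ad}v\|=t_1/\sqrt p$.

(2) Along a unit speed geodesic, $f=\mu_\xi$ satisfies $f\ge0$ and $f''\le f/2$. If $f'+f/\sqrt2$ were negative somewhere, it would tend to $-\infty$, and $f$ would become negative. Reversing the geodesic gives the other inequality. The flow $e^{it\xi}$ is gradient descent for a convex function on a complete manifold, so it exists for all $t\ge0$.

(3) Put $N=\nabla\mu_\xi$ and $N'=\nabla\mu_{\xi'}$. These fields commute, so $A_\xi N'=A_{\xi'}N$. Along the flow of $-N$, the functions $\langle N,N'\rangle$, $|N'|^2$ and $|N|^2$ have the nonpositive derivatives
$$-2\langle A_{\xi'}N,N\rangle,\qquad-2\langle A_\xi N',N'\rangle,\qquad-2\langle A_\xi N,N\rangle.$$
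Also $\int|N|^2dt<\infty$, because $\mu_\xi\ge0$. So $\langle N,N'\rangle$ decreases to $0$, and hence is nonnegative. ∎

**Lemma 6.** *Let $\beta>0$ and let $\Xi\subset\mathfrak g\setminus\{0\}$ be a $\Gamma$-invariant set of positive elements. Suppose that each set $\Xi_x=\{\xi\in\Xi:\mu_\xi(x)\le2\beta\}$ is finite and commutative. Then there is a $\Gamma$-invariant $\omega$-psh function $\varphi\le0$ such that*
$$\varphi(x)\le\log\frac{|\psi|^2}{|e^{-it\xi}\psi|^2}-\beta t \tag{4}$$
*whenever $\xi\in\Xi$, $t\ge0$, $e^{-it\xi}x\in D$ and $0\ne\psi\in K_{D,x}$.*

*Proof.* Take a finite commuting family $\xi_1,\dots,\xi_l$ in $\Xi$ that contains all $\xi$ with $\mu_\xi(x)<\beta$. For $t\in\mathbb R_{\ge0}^l$ put $\xi(t)=\sum t_a\xi_a$, and define
$$\varphi(x)=\inf\Big\{\log\frac{|\psi|^2}{|e^{-i\xi(t)}\psi|^2}-\beta\sum t_a\ :\ e^{-i\xi(t)}x\in D\Big\}.$$
By Lemma 5(2), an admissible $t$ remains admissible when a coordinate is decreased. By Lemma 5(3), the derivative of the expression in $t_a$ is
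$$\mu_{\xi_a}(e^{-i\xi(t)}x)-\beta\ge\mu_{\xi_a}(x)-\beta.$$
So we may set $t_a=0$ whenever $\mu_{\xi_a}(x)\ge\beta$. Hence $\varphi$ is independent of the family and is $\Gamma$-invariant. Inequality (4) holds by definition if $\mu_\xi(x)<\beta$. Otherwise its right side is nonnegative.

By Lemma 5(2), the single family $\Xi_{x_0}$ serves on a small Stein neighbourhood $U$ of $x_0$. Consider
$$\Omega=\{(x,\zeta)\in U\times\mathbb C^l:\operatorname{Im}\zeta_a>0,\ e^{-\xi(\zeta)}x\in D\}.$$
This is Stein, since its graph is closed in the product of $U$, $l$ half-planes and $D$. Its fibres over $U$ are connected tubes. For a holomorphic frame $\psi(x)$, the function
$$-\log|e^{-\xi(\zeta)}\psi(x)|^2-\beta\sum\operatorname{Im}\zeta_a$$
is plurisubharmonic and independent of $\operatorname{Re}\zeta$. Kiselman's minimum principle [Ki] says that its infimum over the fibres is plurisubharmonic or identically $-\infty$.

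To exclude the latter, choose $x$ where no $X_{\xi_a}$ vanishes. Each $t_a$ is then bounded, since otherwise $\zeta\mapsto e^{\zeta\xi_a}x$ would be a nonconstant entire curve in $D$. The squared norm extends continuously to $K_{\check D}$, so $\varphi(x)>-\infty$. ∎

**Construction of $\varphi_1$.** Suppose that some bad element has $u\neq0$. Then $\Gamma$ contains nontrivial unipotents, so $r=d$ and $m$ is bounded. Put $\nu_0=m!$ and $\beta=16\pi\nu_0$. Let $\Xi$ consist of the elements $\nu_0u=\log\gamma^{\nu_0}$, for the bad elements $\gamma$ with $u\ne0$.

*Positivity.* For $v\in\mathfrak p_x$ and $\eta\in\mathfrak g$,
$$B(\eta,[v,Jv])=\langle A_\eta v,v\rangle.$$
The bisectional curvature is nonpositive, so this identity and Lemma 5(1) show that $-[v,Jv]$ is positive. In $\mathfrak{sl}_2(\mathbb R)$, the field $\partial_\tau$ is a limit of positive multiples of conjugates of the rotation $(1+\tau^2)\partial_\tau$. By (S3), each $\xi\in\Xi$ is therefore a limit of elements $-[v,Jv]$. So $\xi$ is positive, and
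$$B(\xi',\operatorname{Ad}(g)\xi)\le0\qquad(\xi,\xi'\in\Xi,\ g\in G). \tag{5}$$

*Finiteness.* Since $B(\xi,\xi)=0$, we have $|\xi|_x^2=2|\nabla\mu_\xi|^2\le\mu_\xi(x)^2$. As $e^\xi\in\Gamma$, the set $\Xi_x$ is finite.

*Commutativity.* Let $\xi,\xi'\in\Xi_x$ and $T=4\operatorname{ad}\xi\operatorname{ad}\xi'$. By (S1), $2\operatorname{ad}\xi$ is an integer polynomial in $\operatorname{Ad}e^\xi$. So $T$ is $F$-linear and preserves a lattice in $\mathfrak g$. Its operator norm is at most $32\beta^2/p$, and its trace norm is at most $16\beta^2$.

Suppose that $T$ is not nilpotent. Then it has at least $d$ nonzero eigenvalues, and the product of all its nonzero eigenvalues is an integer. This forces $p\le32\beta^2$ and, by the arithmetic–geometric mean inequality, $d\le16\beta^2$. That is impossible for large $n$. So $T$ is nilpotent and $B(\xi,\xi')=0$. The function in (5) thus has a maximum at $g=1$, and differentiating gives $[\xi,\xi']=0$.

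Let $\varphi_1$ be given by Lemma 6. Apply (4) at $\Phi(\tau,w)$, with $\xi=\nu_0u$ and $t=(\operatorname{Im}\tau-y_0)/\nu_0$ for a fixed large $y_0$. For $0\le\operatorname{Re}\tau\le1$, the point $e^{-it\xi}\Phi$ stays in a compact subset of $D$ by (S2). The quotient of norms grows polynomially in $\operatorname{Im}\tau$, and $-\beta t=4\log|q|^2+O(1)$. So $\varphi_1$ clears $E$. ∎

## 6. Bad elements of finite order

From now on, "bad element" means bad element of finite order.

Let $V$ be the standard representation over $\overline{\mathbb Q}$ if $p\to\infty$, in which case the type is classical. Let $V$ be the adjoint representation if $p$ is bounded. The *angle* of $e^{2\pi i\alpha}$ is the distance from $\alpha$ to $\mathbb Z$.

**Lemma 7.** *Let $g$ be an automorphism of finite order of a factor $D_j$, with age $a<1$ at a fixed point $o$.*

1. *Some $\xi\in\mathfrak k_o$ has weights $\theta_i$ in an eigenbasis of $g$, with one possible exception. In type IV the weights may instead be the residues of the $\theta_i$ modulo $\frac12$.*
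2. *The element $g$ has a lift of finite order to $V$ whose eigenvalues, counted with multiplicity, have total angle at most $Ca/\operatorname{rank}D_j$.*

*Proof.* Any sum of $\theta_i$ with distinct indices lies in $[0,1)$. So a congruence modulo $1$ between two such sums is an equality.

*Type IV, of dimension $l\ge3$.* On $T_o$ write $g=e^{2\pi ix}g_0$, with $0\le x<\frac12$ and $g_0\in\mathrm O(l)$. Decompose $g_0$ into plane rotations and at most one line for each eigenvalue $\pm1$. Each plane gives two values $\theta=x\pm y$ with $|y|\le x$. The lines give $x$ or $x+\frac12$.

Give $\xi$ the weights $x\pm y$ on the planes and $x$ on the lines. If $x+\frac12$ occurs, then $lx<\frac12$, so all weights are less than $\frac13$. The eigenvalues on the standard representation have exponents $\pm x$, the $\pm y$, and possibly $0$ and $\frac12$.

*Other types.* An automorphism outside the identity component exists only for $\mathrm I_{s,s}$ with $s\ge3$. After conjugation it exchanges the lines spanned by the matrix units $E_{ij}$ and $E_{ji}$, so its age is at least $3/2$. Hence $g$ lies in a compact maximal torus, and $\theta$ is a function on the positive noncompact roots. We show that this function is linear, which proves (1).

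In the simply laced case, fix a compact simple root $\delta$. There are no root strings of length three, so our first remark shows that $\theta(\alpha+\delta)-\theta(\alpha)$ is independent of $\alpha$. Every positive noncompact root is reached from the simple one by adding compact simple roots, so $\theta$ is linear. In type III of rank at least $3$, the equalities $\theta_{ii}+\theta_{jl}=\theta_{ij}+\theta_{il}$ for distinct $i,j,l$ give $2\theta_{ij}=\theta_{ii}+\theta_{jj}$.

It remains to check (2), which is clear for bounded $p$ and in type IV.

- In type $\mathrm I_{s,t}$ with $s\le t$, write $\theta_{ij}=x_i+y_j$ with $\min y_j=0$, so that $x_i\ge0$. The exponents on $V$ are the $-x_i$ and $y_j$, and $a=t\sum x_i+s\sum y_j$.
- In types $\mathrm{II}_l$ and $\mathrm{III}_l$, write $\theta_{ij}=x_i+x_j$. The exponents are the $\pm x_i$, and $a=(l\mp1)\sum x_i$. The inequalities $x_i+x_j\ge0$ give $\sum|x_i|\le3\sum x_i$. ∎

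For a nonzero algebraic number $\delta$, let $h(\delta)$ be the mean of $\log|\sigma\delta|$ over its conjugates. Let $\Lambda$ be a finite set of roots of unity. Call $\lambda\in\Lambda$ *good in $\Lambda$* if
$$h(\delta_\lambda)\le\tfrac1{10},\qquad\text{where }\delta_\lambda=\prod_{\lambda'\in\Lambda\setminus\{\lambda\}}(\lambda-\lambda').$$

**Lemma 8.** *For each $C_0$ there is $J_0$ with the following property. If $\Lambda\ne\emptyset$ has total angle at most $C_0$ and has no good element, then $|\Lambda|\le J_0$ and some element has angle at least $1/J_0$.*

*Proof.* We have $h(1-\zeta)=\log\ell/\phi(q)$ if the order $q$ of $\zeta$ is a power of a prime $\ell$. For the other $\zeta\ne1$ we have $h(1-\zeta)=0$.

Put $s=|\Lambda|$. For each power $Q$ of $2$, join two elements of $\Lambda$ if their ratio has prime power order in $[Q,2Q)$. Each edge has an endpoint in the set $A$ of elements of angle at least $1/(4Q)$, and $|A|\le\min(s,4C_0Q)$. Let $e(\lambda)$ be the number of neighbours of $\lambda$ in $A$.

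The neighbours of $\lambda$ that belong to one prime lie in a coset of the $q$-th roots of unity. By the bound on the total angle there are at most $C\sqrt Q$ of them. By uniqueness of primary decomposition, a given pair $(\lambda',\lambda'')$ is joined through two different primes to at most two elements $\lambda$. Hence
$$\sum_\lambda e(\lambda)\big(e(\lambda)-C\sqrt Q\big)\le2|A|^2\le CQs.$$
So the mean of $e(\lambda)$ is $O(\sqrt Q)$. It is also $O(Q^3/s)$, because each vertex has at most $4Q^2$ neighbours. The mean of $h(\delta_\lambda)$ is therefore at most
$$C\sum_Q\frac{\log 2Q}Q\min\big(\sqrt Q,\,Q^3/s\big),$$
which tends to $0$ as $s\to\infty$. This bounds $s$.

If $s$ is bounded and all angles are sufficiently small, then all ratios have large order and every element is good. ∎

Let $\Gamma_1\subset\Gamma$ be the group of $F$-linear elements induced by $\mathrm{GL}(V)$. It contains $\Gamma^0$ and the bad elements. Let $\mathcal R\subset\operatorname{End}V$ be the $\overline{\mathbb Z}$-span of the determinant one lifts of its elements. These lifts have integral eigenvalues, by arithmeticity. So $\mathcal R$ is a ring with integral traces, and all its elements have integral eigenvalues. If $P_\lambda$ is a spectral projector of a lift of finite order with spectrum $\Lambda$, then $\delta_\lambda P_\lambda\in\mathcal R$.

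For an embedding $\sigma:\overline{\mathbb Q}\to\mathbb C$ over a compact place, the determinant one lifts are unitary for a definite form. Over a noncompact place, each $x\in D$ gives an operator norm $\|\cdot\|_x$ on $\operatorname{End}V^\sigma$, and
$$\|\cdot\|_{e^vo}\le e^{2\|\operatorname{ad}v\|}\,\|\cdot\|_o\qquad(v\in\mathfrak p_o). \tag{6}$$

The next lemma plays the role of an arithmetic Margulis lemma, with constants independent of the dimension.

**Lemma 9.** *Let $P,P'$ be spectral projectors of lifts of finite order of elements of $\Gamma_1$. Suppose that $\delta\delta'[P,P']$ has integral eigenvalues, where $h(\delta),h(\delta')\le\frac1{10}$. Suppose also that $\rho\ge20$, and that for some $x$ both projectors have $\|\cdot\|_x\le e^{\rho/10}$ under every embedding over a noncompact place. Then $P$ and $P'$ commute.*

*Proof.* Over compact places, $P$ and $P'$ are orthogonal projectors. So $[P,P']$ is skew-Hermitian there, of norm at most $\frac12$. If it is nonzero, it has a nonzero eigenvalue $t$. Then
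$$0\le h(\delta\delta't)\le\tfrac15-(1-\rho^{-1})\log2+\rho^{-1}\big(\log2+\rho/5\big)<0,$$
a contradiction. ∎

## 7. Construction of $\varphi_2$ when $\operatorname{rank}D\to\infty$

Let $\gamma$ be bad. On some factor, the ratio of its age to the rank is less than $1/\operatorname{rank}D$. By Lemma 7, a lift of $\gamma$ has total angle $o(1)$ there. Call this a *small place* of $\gamma$.

At that place the eigenvalues of $\operatorname{Ad}\gamma$ are close to $1$, and are not all equal to $1$. So $m\to\infty$, and $\rho\to\infty$ by Lemma 4. Moreover $-1$ is not an eigenvalue of $\operatorname{Ad}\gamma$ at any place.

Let $\xi_\gamma$ be the sum over the factors of the elements given by Lemma 7(1). It is positive by Lemma 5(1). No $\theta_i$ equals $\frac12$, so its zero set is $\operatorname{Fix}\gamma$ and its nonzero weights are at least $1/(2m)$. Let $\Xi$ be the set of all $\xi_\gamma$, and take $\beta=10$.

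**Claim.** *If $\xi_\gamma,\xi_{\gamma'}\in\Xi_x$, then $\gamma$ and $\gamma'$ commute.*

Use the same letters for lifts of finite order. By Lemma 5(1) and (6), their powers and spectral projectors have norm at most $Cm^2\le C\rho^{10}$ at $x$, over all noncompact places.

We show, one at a time, that the spectral projectors of $\gamma$ commute with $\gamma'$. Let $\Lambda$ be the set of eigenvalues not yet treated. Then $\Pi=\sum_{\lambda\in\Lambda}P_\lambda$ commutes with $\gamma$ and $\gamma'$. By Lemma 8, applied at a small place of $\gamma$, some $\lambda$ is good in $\Lambda$. On $\Pi V$ we have
$$\delta_\lambda P_\lambda=\prod_{\lambda'\in\Lambda\setminus\{\lambda\}}(\gamma-\lambda').$$

Put $P_a=\gamma'^aP_\lambda\gamma'^{-a}$. The operator $\delta_\lambda^2[P_a,P_b]$ agrees on $\Pi V$ with an element of $\mathcal R$, and vanishes on $(1-\Pi)V$. So it has integral eigenvalues. The norms of the $P_a$ are polynomially bounded in $\rho$, so they commute by Lemma 9.

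Thus $\gamma'$ permutes the joint eigenspaces of the $P_a$. A cycle of length $l\ge2$ would put a coset of the $l$-th roots of unity in the spectrum of $\gamma'$. This is impossible at a small place of $\gamma'$. So $\gamma'$ preserves each joint eigenspace and commutes with $P_\lambda$. The claim follows.

The commuting elements $\gamma,\gamma'$ have a common fixed point. On each factor of its tangent space, $A_{\xi_\gamma}$ is a function of $\gamma$, and likewise for $\gamma'$. So $\xi_\gamma$ and $\xi_{\gamma'}$ commute. The set $\Xi_x$ is finite, because it consists of commuting semisimple elements with finitely many possible spectra.

Let $\varphi_2$ be given by Lemma 6, and let $E$ be a bad divisor with monodromy $\gamma$ of finite order. In Harish-Chandra coordinates centred at $z_\infty$ we have $z_i(\Phi)=O(|q|^{\theta_i})$ and $z_i(\Phi)\to0$. The map $e^{-it\xi_\gamma}$ multiplies $z_i$ by $e^{a_it}$, where $0\le a_i\le\theta_i$ are the weights.

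Take $t=-\log|q|-t_0$ with $t_0$ large. Then $e^{-it\xi_\gamma}\Phi$ stays near $z_\infty$, and (4) gives
$$\varphi_2(\Phi)\le\Big(2\sum a_i-10\Big)t+O(1)\le4\log|q|^2+O(1).$$
So $\varphi_2$ clears $E$. ∎

## 8. Construction of $\varphi_2$ when $\operatorname{rank}D$ is bounded

Now $r$ is bounded and $p\to\infty$. The factors are all of type $\mathrm I_{s,t}$ with $s$ bounded, or all of type IV. The numbers $n$, $p$ and $N=\dim V$ have bounded ratios.

The group is given by a central simple algebra $\mathcal A$ of degree $N$ with an involution $*$. Its centre $F'$ is a CM extension of $F$ in type I, and is $F$ in type IV. We have $\mathcal A\otimes_{F'}\overline{\mathbb Q}=\operatorname{End}V$.

The ring $\mathcal O=\mathcal A\cap\mathcal R$ has integral traces and spans $\mathcal A$, so it is an order. It is stable under $*$ and under conjugation by $\Gamma^0$. The spectral projectors of a bad element are self-adjoint at every place. By Skolem–Noether, $\operatorname{Gal}(\overline{\mathbb Q}/F')$ permutes them.

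### 8.1 Special subvarieties containing the fixed loci

To each bad $\gamma$ we attach a commutative $*$-stable $F'$-algebra $\mathcal C\subset\mathcal A$ with $\mathcal C\ne F'$, consisting of combinations of spectral projectors of $\gamma$. We choose it for one element of each $\Gamma^0$-conjugacy class, and take all $\Gamma^0$-conjugates.

**(a) The degree $d$ tends to infinity, and some eigenvalue $\lambda$ is good in the spectrum of $\gamma$.** Let $\mathcal C\otimes\overline{\mathbb Q}$ be generated by the Galois conjugates of $P_\lambda$. At most $m$ of the $\theta_i$ are nonzero, so the formulas in Lemma 7 give $\dim\mathcal C\le Cm$.

**(b) The degree $d$ tends to infinity, and no eigenvalue is good.** By Lemmas 7 and 8, the number of distinct eigenvalues is bounded, and one of them has bounded multiplicity. Sum over the Galois orbit of its projector to define
$$b=\sum_\lambda\Big(\prod_{\lambda'\ne\lambda}(1-\lambda'/\lambda)(1-\lambda/\lambda')\Big)P_\lambda\in\mathcal O,$$
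and put $\mathcal C=F'[b]$.

**(c) The degree $d$ is bounded.** Then $m$ is bounded. In Lemma 7, the numbers $x_i$ (type I) and $x$ (type IV) are $O(1/n)$ and have bounded denominators, so they vanish. Hence at each noncompact place a lift of $\gamma$ is the identity on the orthogonal complement of a positive definite subspace of bounded dimension.

Let $1-P$ be the projector onto the eigenspace of dimension greater than $N/2$. It is Galois invariant. Averaging the powers of the lift shows that $b=m!\,P$ lies in $\mathcal O$. Put $\mathcal C=F'[b]$.

In cases (b) and (c), the element $b$ is nonzero and self-adjoint. It has bounded rank, and bounded eigenvalues at every place.

Let $Z_{\mathcal C}\subset D$ be the fixed set of the unitary elements of $\mathcal C\otimes\mathbb R$. These elements span $\mathcal C\otimes\mathbb R$ and are polynomials in the lifts of $\gamma$. At a fixed point of $\gamma$ they preserve the negative subspace, and in type IV also its orientation. So $Z_{\mathcal C}$ is a proper totally geodesic complex submanifold containing $\operatorname{Fix}\gamma$.

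The centraliser of $\mathcal C$ is a reductive $F$-subgroup. It acts transitively on $Z_{\mathcal C}$ and contains the circle of scalar rotations at each point of it. So $Z_{\mathcal C}$ covers a Shimura subvariety of $X$.

Let $\mathcal Z$ be the set of all $Z_{\mathcal C}$. It consists of finitely many $\Gamma^0$-orbits. Let $\Gamma'\subset\Gamma^0$ be neat, of finite index, and normal in $\Gamma$. For $Z\in\mathcal Z$ with stabiliser $\Gamma'_Z$, put $v(Z)=\int_{\Gamma'_Z\backslash Z}(\omega/2\pi)^{\dim Z}$. Define
$$\Sigma=\frac1{v(\Gamma')}\sum_{Z\in\Gamma'\backslash\mathcal Z}v(Z).$$

**Lemma 10.** *If $\Gamma'$ is sufficiently small and $(1+16m)^n\,\Sigma<1$, then $\varphi_2$ exists.*

*Proof.* Let $dz$ be the coordinate $n$-form on $D$. The metric $\omega$ dominates a multiple of the Euclidean metric, so $|\partial_i\otimes dz^3|$ is at most a multiple of $|dz|^2$, and hence of $\kappa(x,0)$. By (1), the Poincaré series of the tensors $\partial_i\otimes dz^3$ are bounded $\Gamma'$-invariant sections of $T_D\otimes K_D^3$.

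As $\Gamma'$ shrinks, these series converge pointwise to their first terms. So for small $\Gamma'$, bounded invariant sections generate $T_D\otimes K_D^3$ at some point of each $Z\in\mathcal Z$.

Let $Z$ have codimension $l$, and choose $l$ such sections that span its normal space at one point. Suppose that a bounded form of weight $k$ for $\Gamma'$ vanishes to order $j$ along $Z$. Contract its $j$-th normal derivative with the monomials of degree $j$ in the chosen sections. This gives bounded $\Gamma'_Z$-invariant sections of $K_D^{k+3j}|_Z$. If they all vanish, the form vanishes to order $j+1$.

Bounded sections extend to the normalisation of the closure of the image of $Z$, on which $L$ is ample of degree $v(Z)$. Put $M=4m$. As $k\to\infty$, vanishing to order $Mk$ along $Z$ therefore imposes at most
$$(1+o(1))\frac{(Mk)^l}{l!}\,\frac{((1+3M)k)^{n-l}}{(n-l)!}\,v(Z)\le(1+o(1))\frac{k^n}{n!}(1+4M)^nv(Z)$$
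linear conditions.

By hypothesis, some nonzero bounded form of weight $k$ vanishes to order $Mk$ along every $Z\in\mathcal Z$. The product $s$ of its $\Gamma/\Gamma'$-translates is a bounded form for $\Gamma$, of some weight $k'$. It vanishes to order $Mk'$ along $\operatorname{Fix}\gamma$ for every bad $\gamma$.

At a bad divisor with monodromy $\gamma$, the distance from $\Phi$ to $\operatorname{Fix}\gamma$ is $O(|q|^{1/m})$. So $\varphi_2=\frac1{k'}\log|s|^2$ clears it. ∎

### 8.2 Volumes of tubes

Use now the metric $B/p$. Let $\mathcal N_R(x)$ be the number of $Z\in\mathcal Z$ within distance $R$ of $x$. Let $\overline{\mathcal N}_R$ be its mean over $\Gamma^0\backslash D$.

**Lemma 11.** *For $R\ge1$ we have $\Sigma\le C^ne^{-cnR}\,\overline{\mathcal N}_R$, with $C,c$ independent of $R$.*

*Proof.* Let $Z$ have codimension $l$, and let $v$ be a normal vector. Let $T$ be the nonnegative square root of the Jacobi operator $(\operatorname{ad}v)^2$ on $\mathfrak p$. The differential of the normal exponential map at $v$ is $\cosh T$ on vectors tangent to $Z$ and $\sinh T/T$ on normal vectors. Since $T\coth T\ge1$, its determinant is at least $\det(\sinh T/T)$.

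The eigenvalues of $T^2$ are at most $|v|^2$, and their sum is $p|v|^2/2\ge cn|v|^2$. So at least $cn$ eigenvalues of $T$ exceed $c|v|$, and the determinant is at least $C^{-n}e^{cn|v|}$. Integrating over $R/2\le|v|\le R$, the tube of radius $R$ has volume at least $C^{-n}e^{cnR}/l!$ per unit volume of $Z$.

On the other hand,
$$\frac{v(Z)}{v(\Gamma')}=\frac{(n-l)!}{n!}\Big(\frac{4\pi}p\Big)^l\frac{\operatorname{vol}(\Gamma'_Z\backslash Z)}{\operatorname{vol}(\Gamma'\backslash D)}\le\frac{\operatorname{vol}(\Gamma'_Z\backslash Z)}{l!\,\operatorname{vol}(\Gamma'\backslash D)}.$$
By unfolding, $\int_{\Gamma'\backslash D}\mathcal N_R$ is the sum of the volumes of the tubes modulo their stabilisers. The lemma follows. ∎

### 8.3 Counting

We use the polynomial method of Frankl and Wilson [FW].

**Lemma 12.** *Let $Q:\mathbb Z^a\to\mathbb Z^e$ be a quadratic map and $\ell$ a prime. Let $S\subset\mathbb Z^a$ satisfy $Q(v-v')\not\equiv0\pmod\ell$ for all distinct $v,v'\in S$. Then $|S|\le\binom{a+2\ell e}{2\ell e}$.*

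*Proof.* The polynomials $f_v(z)=\prod_i\big(1-Q_i(v-z)^{\ell-1}\big)$ over $\mathbb F_\ell$ have degree at most $2\ell e$. They are linearly independent, because $f_v(v')$ is $1$ for $v'=v$ and $0$ for the other $v'\in S$. ∎

**Lemma 13.** *If $d\to\infty$ and $R=\rho/20$, then $\overline{\mathcal N}_R\le d^{Cn}+N^{Cd}$. If $d$ is bounded and $R$ is fixed, then $\overline{\mathcal N}_R\le N^{C_R}$.*

*Proof.* At points of $Z_{\mathcal C}$, the elements of $\mathcal C\otimes\mathbb C$ are normal operators. So by (6), if $x$ is within distance $R$ of $Z_{\mathcal C}$, their norms at $x$ are at most $e^{2R}$ times their spectral radii. We count the algebras $\mathcal C$ that are this close to $x$.

*Type (a).* The generating projectors of all these algebras have norm at most $e^{\rho/10}$. They commute by Lemma 9, and they have at most $N$ joint eigenspaces. Each algebra corresponds to a partition of these eigenspaces into at most $Cm$ parts. So there are at most $(Cm)^N\le d^{Cn}$ algebras.

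*Types (b) and (c), when $r<d$.* On the self-adjoint elements of $\mathcal O$, consider the reduced trace $Q(b)=\operatorname{Trd}(b^2)\in\mathcal O_F$. It is positive definite at a compact place. For two distinct elements $b,b'$ that we are counting, $Q(b-b')$ is therefore nonzero, and its norm to $\mathbb Q$ has absolute value at most $C^de^{4rR}$.

So $Q(b-b')$ is nonzero modulo any prime $\ell>Ce^{4R/\rho}$. Lemma 12, with $a\le2dN^2$ and $e=d$, gives the stated bounds.

*Type (c), when $r=d$.* Here isotropic vectors intervene, and we bound only the mean. We work on the sum over the places of the real quadratic or complex Hermitian spaces, with the positive definite norm determined by $x$.

Let $\mathcal I$ be the set of nonzero $y\in\mathcal O$ that at each place have the form $\sum e_ie_i^*$, with the $e_i$ spanning an isotropic subspace. Let $|y|_x$ be the sum of the $|e_i|_x^2$ over all places, which is the trace norm of $y$. Put
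$$\eta(x)=\min\big(1,\min_{y\in\mathcal I}|y|_x\big)>0.$$
If $|y|_x,|y'|_x\le\frac12$, then the integer $\operatorname{Tr}_{F/\mathbb Q}\operatorname{Trd}(yy')=\sum|(e_i,e'_j)|^2$ is less than $1$, so it is zero. The images of all such $y$ therefore span an isotropic subspace $I(x)$. Its dimension is bounded.

We first prove the pointwise bound
$$\mathcal N_R(x)\le N^{C_R}\,\eta(x)^{-C}. \tag{7}$$
Let $S$ be the set of elements $b$ to be counted. Fix $b_0=m!\,P_0\in S$, with positive definite image $W_0$. We count the products $bb_0$ for $b\in S$.

On the lattice $\{a\in\mathcal O:a=aP_0\}$ put $Q(a)=a^*a$. Its values lie in $\mathcal O\cap P_0\mathcal AP_0$. This lattice has bounded rank and carries the positive definite integral form $z\mapsto\operatorname{Tr}_{F/\mathbb Q}\operatorname{Trd}(z^*z)$. For $a$ a difference of two products, this form is at most $C_R$ on $Q(a)$. So there is a prime $\ell$, bounded in terms of $R$, such that $Q(a)\equiv0\pmod\ell$ implies $Q(a)=0$. By Lemma 12, any set of products with $Q\neq0$ on all differences has at most $N^{C_R}$ elements.

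Now suppose that $a\ne0$ and $Q(a)=0$. Then $a$ has isotropic image, and $aa^*\in\mathcal I$. The number $|aa^*|_x$ is the squared Hilbert–Schmidt norm of $a|_{W_0}$. By isotropy, it is twice the squared norm of the component of $a$ mapping $W_0$ to the negative subspace at $x$. These components lie in a space of bounded dimension. So we can divide the products into $C_R$ classes such that, for differences within a class, $Q(a)=0$ implies $|aa^*|_x\le\frac12$.

Such differences $a$ lie in the unit ball of $\operatorname{Hom}(W_0,I(x))$, and any two of them are at least $\eta(x)^{1/2}$ apart. So there are at most $C\eta(x)^{-C}$ of them. Taking in each class a maximal subset with $Q\ne0$ on differences, we find at most $N^{C_R}\eta(x)^{-C}$ products.

Choose at most $N$ elements $b_0\in S$ whose images span the sum of the images of all $b\in S$. Each $b$ is determined by its image, and that image is spanned by the images of boundedly many products $bb_0$. This proves (7).

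It remains to bound the mean of $f=\eta^{-k}$ for a fixed $k\ge2$. We use a random walk, in the manner of Eskin and Margulis [EM]. At each place, pair an orthonormal basis of the negative subspace at $x$ with a uniformly random orthonormal family of the same size in the positive subspace. Apply the hyperbolic rotation of parameter $1$ in each of the resulting planes. This moves $x$ to a random point $x'$, and the walk preserves volume.

The space $I(x)$ has bounded dimension and $N\to\infty$. So with probability $1-o(1)$ the random positive vectors are almost orthogonal to $I(x)$. Squared norms on $I(x)$ are then multiplied by $(1+\cosh2)/2+o(1)>2$. In every case, squared norms are multiplied by at least $e^{-2}$.

Thus $\eta(x')\ge e^{-2}\eta(x)$ always, and $\eta(x')\ge\min(2\eta(x),e^{-2}/2)$ with probability $1-o(1)$. The averaging operator $\mathcal M$ of the walk therefore satisfies $\mathcal Mf\le f/2+C$. For every $T>0$, invariance of volume shows that the mean of $\min(f,T)$ is at most the mean of $\min(2^{-j}f+2C,\,T)$. Let $j\to\infty$ and then $T\to\infty$. The mean of $f$ is at most $2C$, and (7) gives the lemma. ∎

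### 8.4 End of the proof

By Lemmas 4 and 11,
$$(1+16m)^n\,\Sigma\le(Cd^5)^ne^{-cnR}\,\overline{\mathcal N}_R.$$
If $d\to\infty$, take $R=\rho/20\ge cd$. By Lemma 13 the right side is at most $(Cd^5)^ne^{-cnd}(d^{Cn}+N^{Cd})$, which tends to $0$.

If $d$ is bounded, fix $R$ so large that $Cd^5e^{-cR}<\frac12$. The right side is then at most $2^{-n}N^{C_R}$, which also tends to $0$.

In both cases Lemma 10 provides $\varphi_2$. This proves Proposition 3, and with it Theorem A and the Main Theorem. ∎
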